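\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\GG}{\mathbb G}
\newcommand{\J}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\Ent}{\mathsf S}
\newcommand{\ent}{\mathsf s}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\title{Spin-glass order and replica symmetry breaking\\ on a three-dimensional periodic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
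\maketitle

\begin{abstract}
We prove that the Edwards--Anderson model has a spin-glass phase on a finite-dimensional lattice. For every $\beta_0>0$ we construct a connected $\Z^3$-periodic graph of bounded degree with the following property. At all inverse temperatures near $\beta_0$, the Ising model with independent standard Gaussian couplings on its edges has long-range order of $\E\langle\sigma_u\sigma_v\rangle^2$, broken spin-flip symmetry, and a replica overlap whose modulus does not concentrate. The non-concentration and the non-uniqueness of the Gibbs state persist in a weak random field. To our knowledge this is the first proof of spin-glass order for Ising spins with symmetric i.i.d.\ pair couplings on a graph of bounded degree and polynomial growth. The unit cell is large and not explicit, and the cubic lattice remains open. The proof has two parts. A near-critical Sherrington--Kirkpatrick model followed by many layers of spins gives a finite graph whose effective interaction is that of a random energy model. A transfer theorem, based on entropy inequalities and on log-concavity of the gauge-fixed couplings, turns such interactions into a Peierls bound for the overlap.
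\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Spin glasses in finite dimensions}

Edwards and Anderson \cite{EA} proposed in 1975 that spins with short-range couplings of random sign freeze in random directions at a positive temperature. Two questions have dominated the subject since. Does such a phase exist in a finite dimension? If it does, is the replica overlap broadly distributed and the phase stable in a field, as in mean-field theory, or does neither happen, as in the droplet theory \cite{FH}?

Order has been established on graphs that are far from Euclidean: the complete graph \cite{Tal}, trees \cite{CCST} and expanders \cite{Placke}. Collet and Eckmann \cite{CE} treated diamond hierarchical lattices with very many branches. Pei \cite{Pei} recently reached the diamond lattice that represents $\Z^3$ in the Migdal--Kadanoff approximation, and his paper is our starting point. That lattice has unbounded degrees and an exact renormalization map, and it is three-dimensional only in the sense of scaling. On $\Z^d$ there are results at zero temperature \cite{Chat} and on percolation of two-replica clusters \cite{PeiBlue}, but they do not give order at positive temperature. We know of no earlier graph of bounded degree and polynomial growth on which symmetric i.i.d.\ Ising couplings were proved to order.

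\subsection{The obstruction}

Symmetric couplings single out no reference configuration, so a contour argument has to be applied to the overlap of two replicas. This meets two difficulties. In mean-field theory with pair couplings the overlap takes a continuum of values \cite{Zhou,Lop}. An interface can therefore spread out, and it is not expected to have a surface tension \cite{FPV}. The second difficulty remains even when the overlap has a gap. The phases in which the replicas agree and disagree are not related by a symmetry, and no convergent expansion is available for them. An estimate of the cost of a contour is useless if it has an error proportional to the enclosed volume, however small the constant.

\subsection{Results}

Theorem~\ref{thm:A} gives a $\Z^3$-periodic graph on which the standard Gaussian model has spin-glass order in an interval of temperatures. On this graph the second question has the mean-field answer: the modulus of the overlap on a sublattice does not concentrate, with or without a weak random field. Theorem~\ref{thm:B} is a statement about finite graphs. It says that Gaussian pair couplings can produce nearly uncorrelated free energies for all configurations of $k$ marked spins, up to the global flip.

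\subsection{The mechanism}

\emph{Random energies from pair couplings.} Just below its critical temperature, the Sherrington--Kirkpatrick (SK) model is described by a Ruelle cascade with small parameters. We couple a new layer of spins to it, a further layer to that one, and so on. The cascade weights are invariant under this operation, while each layer decreases the normalized overlap of distinct states, as in a deep random neural network \cite{Poole}. In the limit the states are orthogonal and have Poisson--Dirichlet weights. Spins coupled strongly to the last layer then feel independent random energies, as in Derrida's model \cite{Der}. This removes the first difficulty.

\emph{Transfer to the bulk.} We put $M$ spins at each point of $\Z^3$ and join neighbouring blocks by copies of this finite graph. The result resembles the short-range random energy models of \cite{CFP,FPR}. For a set $B$ of blocks with $n$ boundary edges, let $Y(B)$ be the free energy that a Gibbs sample carries in $B$, minus the free energy of $B$ under an unrelated boundary condition. We prove three facts.
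\begin{enumerate}
\item $\E Y(B)\ge cMn$. An entropy inequality of Shearer's type \cite{CGFS}, averaged over translations, cancels the volume terms exactly. This removes the second difficulty.
\item If the boundary of $B$ is an interface of the overlap, then $Y(B)\ll Mn$. The reason is that one replica reads energies there which the other has not optimized.
\item $Y(B)$ is close to its mean for all contours at once. This is an Imry--Ma estimate \cite{IM}. It uses the coarse-graining of Fisher, Fr\"ohlich and Spencer \cite{FFS} (see also \cite{DZ}), and it is where the dimension enters.
\end{enumerate}
Concentration comes from the log-concavity of the couplings after a gauge transformation \cite{Nis} by a Gibbs sample. Related convexity arguments for mean-field models appear in \cite{Chen,BM}. A decorated lattice was used for a different purpose, reentrant ferromagnetism, in \cite{PeiRe}.

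\subsection{Organization}

Section~\ref{sec:model} states the theorems and Section~\ref{sec:gauss} collects Gaussian facts. Section~\ref{sec:transfer} proves the transfer theorem, Section~\ref{sec:gadget} proves Theorem~\ref{thm:B}, and Section~\ref{sec:lattice} combines them. Section~\ref{sec:discussion} lists open problems. Three auxiliary lemmas are proved in Appendix~\ref{app}.

\section{Model and results}\label{sec:model}

\subsection{Periodic lattices, Gibbs measures and replicas}

A \emph{three-dimensional periodic lattice} is a connected simple graph $\GG$ on which $\Z^3$ acts freely by automorphisms, with finitely many orbits of vertices and edges. It has bounded degree and is quasi-isometric to $\Z^3$. For $L\ge4$ a power of two, let $\GG_L=\GG/L\Z^3$. Its Gibbs measure is proportional to
\begin{equation}\label{eq:EA}
\exp\Big(\beta\sum_{uv\in E(\GG_L)}J_{uv}\sigma_u\sigma_v+h\sum_{u\in V(\GG_L)}J_u\sigma_u\Big),\qquad \sigma_u=\pm1,
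\end{equation}
where all $J_{uv}$ and $J_u$ are independent standard Gaussian variables. The case $h=0$ is the Edwards--Anderson model.

We write $\langle\cdot\rangle$ for the Gibbs average, $\sigma,\tau$ for two replicas, and $\Pp,\E$ for the joint law of couplings and replicas. Put $q_u=\sigma_u\tau_u$. Let $R$ be the average of $q_u$ over all vertices, and $R_\cT$ its average over a $\Z^3$-invariant vertex set $\cT$.

\subsection{Theorem A: a spin-glass phase in three dimensions}

\begin{mainthm}\label{thm:A}
Let $\beta_0>0$ and $\vartheta\in(0,1)$. There are a three-dimensional periodic lattice $\GG$, a nonempty invariant vertex set $\cT$, and constants $c,\delta,\eta>0$ such that the following hold for $|\beta-\beta_0|\le\eta$, $0\le h\le\eta$ and every $L$.
\begin{enumerate}
\item[\textup{(i)}] \emph{Long-range order.} $\E\langle\sigma_u\sigma_v\rangle^2\ge1-\vartheta$ for all $u,v\in\cT$, and $\E\langle R^2\rangle\ge c$.
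\item[\textup{(ii)}] \emph{Replica symmetry breaking.}
\[
\Pp(|R_\cT|\ge1-\delta/2)\ge\tfrac12,\qquad \Pp(|R_\cT|\le1-\delta)\ge c .
\]
\item[\textup{(iii)}] \emph{Gibbs states.} Almost surely there is more than one Gibbs state on $\GG$. If $h=0$, then almost surely some Gibbs state is not invariant under the spin flip, and $\E\sup_\nu\nu(\sigma_u)^2\ge1-\vartheta$ for $u\in\cT$, where $\nu$ ranges over the Gibbs states.
\end{enumerate}
\end{mainthm}

On a graph of bounded degree the Gibbs state is almost surely unique at small $\beta$ \cite{New}. The model on $\GG$ therefore has a phase transition.

\subsection{Theorem B: random energies from pair couplings}

Consider a finite graph with $k$ marked vertices, its \emph{terminals}. Let $Z(s)$ be its partition function at $h=0$ with the terminal spins fixed to $s\in\{\pm1\}^k$. Its \emph{table} is
\[
w(s)=\log Z(s)-2^{-k}\sum_{s'}\log Z(s').
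\]
We have $w(s)=w(-s)$, and $\E w(s)=0$ by gauge symmetry.

\begin{mainthm}\label{thm:B}
There is $b>0$ such that for all $\beta>0$, $k\ge2$ and $\eps>0$ some finite connected graph with $k$ terminals and i.i.d.\ standard Gaussian couplings satisfies, at inverse temperature $\beta$,
\[
\big|\E\,w(s)w(s')-b^2\big(\1\{s=\pm s'\}-2^{1-k}\big)\big|\le\eps\qquad\text{for all }s,s'.
\]
\end{mainthm}

\subsection{Remarks on the statements}

\begin{remark}[Scope]
The lattice depends on $\beta_0$, and we claim nothing about much lower temperatures. The constants $c$ and $\eta$ are very small. The lattice is a subgraph of $\Z^d$ for some finite $d$ (Remark~\ref{rem:Zd}), so Theorem~\ref{thm:A} also applies to a periodically diluted nearest-neighbour model on $\Z^d$.
\end{remark}

\begin{remark}[A contrary claim]
The preprint \cite{IS} asserts that the overlap is self-averaging on $\Z^d$ in a Gaussian random field. By (ii), the analogous assertion for $R_\cT$ on $\GG$ is false. The proof of the key lemma of \cite{IS} lets $L\to\infty$ in an inequality obtained on a parameter interval whose length depends on $L$. We do not see how to justify that step.
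\end{remark}

\section{Gauge fixing and Gaussian facts}\label{sec:gauss}

A \emph{network} consists of finitely many spins and finitely many \emph{bonds} $e$ with weights $b_e\ge0$. A bond is a set of two spins or of one spin; in the latter case it is called a field. Put $\sigma_e=\prod_{u\in e}\sigma_u$. The Gibbs weight is $\exp\sum_eb_eg_e\sigma_e$, with independent standard Gaussian $g_e$, and the partition function is $Z_b(g)$.

We call $X$ \emph{$v$-sub-Gaussian} if $\E e^{t(X-\E X)}\le e^{vt^2/2}$ for all real $t$. This property is preserved by averages and conditional expectations. For a sum, the values of $\sqrt v$ add, with no independence needed.

\begin{lemma}[Gauge fixing]\label{lem:gauge}
Let $\sigma$ be a Gibbs sample of a network and $\hat g_e=g_e\sigma_e$.
\begin{enumerate}
\item[\textup{(a)}] $\sigma$ is uniformly distributed, and every $\sqrt v$-Lipschitz function of $\hat g$ is $v$-sub-Gaussian.
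\item[\textup{(b)}] For any two weight vectors, $\log Z_{b'}(g)-\log Z_b(g)$ is $|b'-b|^2$-sub-Gaussian.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Z_b(g)=Z_b(\hat g)$, the density of $(\sigma,\hat g)$ at $(s,y)$ is proportional to $\exp(-|y|^2/2+b\cdot y-\log Z_b(y))$. This does not depend on $s$, and $\log Z_b$ is convex. The Bakry--\'Emery criterion and Herbst's argument \cite[Ch.~5]{BGL} give (a). The difference in (b) equals $\int_0^1\langle(b'-b)\cdot\hat g\rangle_t\,dt$, where $\langle\cdot\rangle_t$ has weights $b+t(b'-b)$. Apply (a) for each $t$.
\end{proof}

A \emph{pinned partition function} is obtained by fixing some spins at their values in $\sigma$ and summing the Gibbs weight of a family of bonds over the other spins. It is a function of $\hat g$. The derivative of its logarithm in $\hat g_e$ is at most $b_e$ in modulus, and it is zero for bonds outside the family.

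Write $\Ent$ for Shannon entropy, $I$ for mutual information, and $\ent(t)=-t\log t-(1-t)\log(1-t)$. For $t\le\frac12$, a Hamming ball of radius $td$ in $\{\pm1\}^d$ has at most $e^{d\ent(t)}$ points.

\begin{lemma}[Few near-maximizers]\label{lem:few}
Let $\Psi:\{\pm1\}^d\to\mathbb R$, let $z$ be standard Gaussian in $\mathbb R^d$, and let $0<t<\frac12$. The expected number of $x$ at which $\Psi(x)+z\cdot x$ is within $t^2d$ of its maximum is at most $e^{d(\ent(t)+2t)}$.
\end{lemma}

\begin{lemma}[Entropy gives energy]\label{lem:convert}
For every $c>0$ there is $c'\in(0,1)$ with the following property. Let $X\in\{\pm1\}^d$ and $\J$ be random, with $d\le d'$ and $\Ent(X\mid\J)\ge cd'$. Then on an extension of the probability space there is a standard Gaussian vector $z'$, independent of $\J$, with $\E\,z'\cdot X\ge c'd'$.
\end{lemma}

\section{From random energies to the bulk}\label{sec:transfer}

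\subsection{Block models and the transfer theorem}

Let $\T=(\Z/L\Z)^3$. A \emph{block model} has a block $\sigma_x\in\{\pm1\}^M$ of terminal spins at each $x\in\T$. A copy of a fixed network, the \emph{site piece}, is attached to each block. A copy of a second network, the \emph{edge piece}, is attached in the same way to each pair of blocks $(x,x+e_i)$. Different pieces share only terminals. In this section $e$ denotes an edge of $\T$.

Let $Z_p$ be the partition function of the piece $p$, as a function of its terminals. Given $\lambda>0$, put $W_p=\lambda^{-1}(\log Z_p-\E\log Z_p)$. By gauge symmetry the subtracted mean does not depend on the terminals. The Gibbs law $\mu$ of the terminals is thus proportional to $e^{\lambda H}$, where $H=\sum_pW_p$.

We compare $W_p$ with the \emph{ideal energies}
\begin{equation}\label{eq:ideal}
G_x(\sigma_x)=a\sum_{i=2}^Mz_{x,i}\,\sigma_{x,1}\sigma_{x,i},\qquad
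G_e(s)=\sqrt{M/N}\sum_{j\in\{1,\dots,2M\}^k}\gamma_{e,j}([s_j]).
\end{equation}
Here $N=(2M)^k$, $s\in\{\pm1\}^{2M}$ lists the two blocks of $e$, and $[s_j]$ is the class of $(s_{j_1},\dots,s_{j_k})$ modulo sign. The $z_{x,i}$ and the \emph{entries} $\gamma_{e,j}(\cdot)$ are independent standard Gaussian variables. If $s$ and $s'$ differ in a fraction $t$ of their coordinates, they read the same entry for a fraction
\[
\xi(t)=(1-t)^k+t^k
\]
of the indices $j$, and $\E G_e(s)G_e(s')=M\xi(t)$. We assume:
\begin{enumerate}
\item[(P1)] The squared weights of each piece sum to at most $\Lambda\lambda^2M$, and $\lambda\ge M$.
\item[(P2)] Each piece can be coupled with its ideal variables so that $\rho_p=\max|W_p-G_p|$ satisfies $\E e^{\theta\rho_p}\le e^{\theta\eps M}$.
\end{enumerate}
Let $\J_p$ consist of the couplings and the ideal variables of $p$. We take the $\J_p$ independent, and identically distributed for each type of piece. Write $\J=(\J_p)$. Note that $\E\rho_p\le\eps M$.

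Let $\chi^\pm_x=1$ if $\sigma_x$ and $\pm\tau_x$ differ in at most $\delta M$ coordinates, and $\chi_x^\pm=0$ otherwise.

\begin{theorem}[Transfer]\label{thm:transfer}
There are absolute constants $a,\delta,\eps>0$ and $k$ with the following property. For all $\Lambda,\theta>0$ there are $c,M_0>0$ such that every block model with $M\ge M_0$ satisfying \textup{(P1)} and \textup{(P2)} has
\[
\Pp(\chi^\pm_x\ne\chi^\pm_y)\le e^{-cM}\qquad\text{for both signs, all $L$ and all }x,y\in\T .
\]
\end{theorem}

The constant $a$ is fixed in Lemma~\ref{lem:energy}. We then take $\delta$ small, then $\eps$ small, and then $k\ge4$ so large that $2^{1-k}\le(\eps/32)^2$ and $\xi\le\eps^2$ on $[\delta/2,1-\delta/2]$. The constants $C,c_0,c_1,c_2$ do not depend on $\delta,\eps,k$, and $o_\eps(1)$ is a function of $\eps$ alone that tends to zero with $\eps$. The constant $c>0$ may depend on all of these and on $\Lambda,\theta$. Finally $M$ is taken large.

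For $A\subset\T$ write $B=\T\setminus A$. Let $\partial A$ be the set of edges between $A$ and $B$, let $n=|\partial A|$, and let $D\subset A$ be the set of their endpoints in $A$. The \emph{pieces of $A$} are those all of whose blocks lie in $A$. Let $H_A$ be the sum of their $W_p$ and $\J_A$ the family of their $\J_p$. Thus $H=H_A+H_\partial+H_B$. Put
\[
F(A)=\frac1\lambda\log\sum_{\sigma_A}e^{\lambda H_A},\qquad
F^+(B)=\E\Big[\frac1\lambda\log\sum_{\sigma_B}e^{\lambda(H_\partial+H_B)(s,\sigma_B)}\,\Big|\,\J_B\Big],
\]
where $s$ is a fixed configuration on $D$. By gauge symmetry of the pieces in $\partial A$, $F^+(B)$ does not depend on $s$. Jensen's inequality for the Gibbs measure of $H_A$ gives
\begin{equation}\label{eq:jensen}
\E F(\T)\ge\E F(A)+\E F^+(B).
\end{equation}
From now on $\sigma$ denotes the terminal configuration. Let $\bar s=\Ent(\sigma\mid\J)/|\T|$, so that
\begin{equation}\label{eq:gibbs}
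\E F(\T)=\E H(\sigma)+\bar s|\T|/\lambda .
\end{equation}

\subsection{The surplus of a free boundary}

\begin{lemma}\label{lem:energy}
$\E G_e(\sigma)\ge c_1M$ and $I(\sigma;\J_e)\ge\kappa:=c_1^2M/2$.
\end{lemma}

\begin{proof}
There are exponentially many points of $\{\pm1\}^{2M}$ that differ pairwise in a fraction of coordinates between $\frac14$ and $\frac34$. On this interval $\xi\le\frac58$. Sudakov's inequality gives $\E\max G_e\ge c_0M$. Set $a=c_0/8$.

Take a perfect matching of $\T$ and maximize $W_e$ on each matched pair. All other pieces contribute zero in the mean, so $\E F(\T)\ge\frac12(c_0-\eps)M|\T|$. Also $\E W_x(\sigma)\le(a+\eps)M$ and $\bar s\le M$. By \eqref{eq:gibbs} and the symmetry between edges, $\E G_e(\sigma)\ge c_1M$ with $c_1=c_0/10$. For fixed $s$, $G_e(s)$ is centred Gaussian with variance $M$. The variational formula for relative entropy therefore gives $I(\sigma;\J_e)\ge(\E G_e(\sigma))^2/2M$.
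\end{proof}

\begin{proposition}[Surplus]\label{prop:surplus}
For every $A\subset\T$,
\[
\E F(A)\ge\E H_A(\sigma)+\bar s|A|/\lambda+2c_2Mn .
\]
\end{proposition}

\begin{proof}
\emph{(1) Entropy.} Order the pieces and put $d_p=I(\sigma;\J_p\mid\J_{<p})$. Then $\sum_pd_p=|\T|(M\log2-\bar s)$. By independence $d_p=I(\sigma,\J_{<p};\J_p)$, which can only decrease when part of $\J_{<p}$ is dropped. Hence $d_e\ge\kappa$, and $I(\sigma;\J_A)$ is at most the sum of $d_p$ over the pieces of $A$.

Average this bound over the translates of $A$. A site lies in $|A|$ translates. An edge of direction $i$ lies in $|A|-n_i/2$ translates, where $n_i$ counts the edges of $\partial A$ in that direction. So $I(\sigma;\J_A)\le|A|(M\log2-\bar s)-\kappa n/2$. Since $\sigma_A$ is uniform,
\[
\Ent(\sigma_A\mid\J_A)\ge\bar s|A|+\kappa n/2 .
\]
Let $A^\circ=A\setminus D$. By the Markov property, $\Ent(\sigma_{A^\circ}\mid\sigma_D,\J_A)=\Ent(\sigma_{A^\circ}\mid\sigma_{\T\setminus A^\circ},\J)$. This is at most $\sum_{x\in A^\circ}\Ent(\sigma_x\mid\sigma_{<x},\J)$ for any fixed order of $\T$. Averaging over translates bounds it by $\bar s|A^\circ|$. Since $\Ent(\sigma_D)\le Mn$, we obtain
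\begin{equation}\label{eq:entropies}
\Ent(\sigma_D\mid\J_A)\ge\kappa n/2,\qquad
\bar s|A|-Mn\le\Ent(\sigma_{A^\circ}\mid\sigma_D,\J_A)\le\bar s|A| .
\end{equation}

\emph{(2) Conversion into energy.} Let $\Phi(s)$ be $F(A)$ with the sum restricted to $\sigma_D=s$. The conditional form of \eqref{eq:gibbs}, together with \eqref{eq:entropies}, gives
\[
\E\Phi(\sigma_D)\ge\E H_A(\sigma)+(\bar s|A|-Mn)/\lambda .
\]
Let $X=(\sigma_{x,1}\sigma_{x,i})_{x\in D,\,i\ge2}$, and let $z$ be the corresponding ideal variables. Then $\Ent(X\mid\J_A)\ge\kappa n/2-n\ge\kappa n/4$. Lemma~\ref{lem:convert} gives a standard Gaussian $z'$, independent of $\J_A$, with $\E z'\cdot X\ge c'Mn$, where $c'$ is absolute.

In $F(A)$ replace $W_x$ by $G_x$ for $x\in D$. This changes the mean by at most $\eps Mn$. Next replace $z$ by $z^t=\sqrt{1-t^2}\,z+tz'$, which does not change the mean. Finally restrict the sum to configurations equal to the sample $\sigma_D$ on $D$. This gives
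\[
\E F(A)\ge\E\Phi(\sigma_D)-2\eps Mn+a\,\E(z^t-z)\cdot X\ge\E\Phi(\sigma_D)+\big(a(c't-t^2)-2\eps\big)Mn .
\]
Take $t=c'/2$ and $c_2=ac'^2/16$.
\end{proof}

\subsection{The local free energy}

We need to divide $-\log\mu(\sigma)$ among the sites. Fix an origin $o\in\T$. The \emph{level} of $x$ is the largest $j\le\log_2L$ such that $2^j$ divides some coordinate of $x-o$. A \emph{$j$-cell} is a connected component of the sites of level at most $j$. It is a cube of side less than $2^{j+1}$, or all of $\T$ if $2^j=L$. A \emph{$j$-tile} is a cube of side $2^{i(j)}$ of the standard dyadic grid, where $i(j)=\lceil19j/20\rceil$. The tiles do not depend on $o$.

Order the sites by decreasing level, and those of level $j$ one $j$-tile after another. For $U\subset\T$ put
\[
\iota^o(U)=-\sum_{x\in U}\log\mu(\sigma_x\mid\sigma_{<x}),\qquad \iota(U)=\frac1{|\T|}\sum_{o\in\T}\iota^o(U).
\]
Then $\iota$ is additive and nonnegative, and $\iota(\T)=-\log\mu(\sigma)$. Summing over the blocks in reverse order shows that $\sum_{\sigma_A}e^{-\iota^o(A)}=1$ for every $\sigma_B$, and that $\langle e^{\iota^o(U)}\rangle=2^{M|U|}$. By H\"older's inequality, for any deterministic sets $U_o$,
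\begin{equation}\label{eq:kernel}
\sum_{\sigma_A}e^{-\iota(A)}\le1,\qquad
\E\exp\Big(\frac1{|\T|}\sum_o\iota^o(U_o)\Big)\le\exp\Big(\frac M{|\T|}\sum_o|U_o|\Big).
\end{equation}

Define
\[
Y(B)=(H_\partial+H_B)(\sigma)+\iota(B)/\lambda-F^+(B).
\]
By \eqref{eq:entropies}, $\Ent(\sigma_A\mid\J)\le\bar s|A|+Mn$. Hence $\E\iota(B)\ge\Ent(\sigma_B\mid\sigma_A,\J)\ge\bar s|B|-Mn$. Combining this with \eqref{eq:jensen}, \eqref{eq:gibbs} and Proposition~\ref{prop:surplus},
\begin{equation}\label{eq:mean}
\E Y(B)\ge c_2Mn .
\end{equation}

\subsection{Interfaces read fresh energies}

Let $\Pi$ be a set of $n$ edges and $S$ the set of their endpoints. Let $\gamma$ be the family of all entries on $\Pi$, and $\gamma'$ an independent copy. For a configuration $s$ on $S$, form $\gamma^s$ from $\gamma$ by replacing the entries that $s$ reads with those of $\gamma'$. Let $G_e^s$ be the resulting energies.

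Let $\rho'_e$ be the maximum of $|G_e(s')-G^s_e(s')|$ over pairs $s,s'$ that differ on the blocks of $e$ in a fraction between $\delta/2$ and $1-\delta/2$. There are at most $16^M$ pairs, and each difference is Gaussian with variance at most $2\eps^2M$. So $\E e^{\rho'_e/\eps}\le e^{5M}$, and
\begin{equation}\label{eq:rhoprime}
\Pp\Big(\sum_{e\in\Pi}\rho_e'>6\eps Mn\Big)\le e^{-Mn}.
\end{equation}

\begin{lemma}[Freshness]\label{lem:fresh}
Let $\omega=(\J_p)_{p\notin\Pi}$. For each $s$ let $\mathcal E_s$ be an event determined by $\gamma^s$, $\omega$ and additional independent randomness. Suppose that $\mathcal E_s$ is increasing in $\gamma^s$ and that $\Pp(\mathcal E_s\mid\omega)\le\pi$. Then, for a Gibbs sample $\tau$,
\[
\Pp(\mathcal E_{\tau_S})\le\pi\,e^{o_\eps(1)Mn}+e^{-cMn}.
\]
\end{lemma}

\begin{proof}
Replace $W_p$ by $G_p$ for the at most $3n$ pieces in $\Pi\cup S$, and call the resulting Hamiltonian $\hat H$. Put $\Psi(s)=\lambda^{-1}\log\sum_{\sigma:\sigma_S=s}e^{\lambda\hat H}$ and
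\[
\mathcal N=\{s:\Psi(s)\ge\max\Psi-9\eps Mn\}.
\]
By (P2), $\max|H-\hat H|\le4\eps Mn$ except with probability $e^{-\theta\eps Mn}$. When this bound holds, $\mu(\tau_S\notin\mathcal N)\le4^{Mn}e^{-\lambda\eps Mn}$.

We have $\E|\mathcal N|\le e^{o_\eps(1)Mn}$. To see this, maximize $\Psi$ over the signs $\sigma_{x,1}$, $x\in S$, with the products $\sigma_{x,1}\sigma_{x,i}$ fixed. Apply Lemma~\ref{lem:few} to the variables $z_{x,i}$, with $d=(M-1)|S|$ and $t^2=C\eps$; here $n/3\le|S|\le2n$. The signs contribute a factor at most $2^{|S|}$.

Fix $s$, and regard both $\{s\in\mathcal N\}$ and $\mathcal E_s$ as functions of the entries of $\gamma$ not read by $s$. The first event is decreasing, since $\Psi(s)$ does not involve these entries. The second is increasing. By Harris's inequality they are negatively correlated given all other variables on which they depend. Given $\omega$, the two conditional probabilities are independent: the first depends on the entries of $\gamma$ read by $s$, the second on $\gamma'$ and the additional randomness. Hence $\Pp(s\in\mathcal N,\mathcal E_s)\le\pi\,\Pp(s\in\mathcal N)$. Sum over $s$.
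\end{proof}

Fix a sign and write $\chi=\chi^\pm$. Let $\mathcal C_A$ be the event that every edge of $\partial A$ has $\chi=1$ at its endpoint in $A$ and $\chi=0$ at its endpoint in $B$.

\begin{proposition}\label{prop:cut}
Let $r=2\sqrt{\ent(\delta)}$. For every $A$ with $n\ge1$,
\[
\Pp\big(\mathcal C_A,\ Y(B)>(r+10\eps)Mn\big)\le e^{-cMn}.
\]
\end{proposition}

\begin{proof}
Take $\Pi=\partial A$. For a configuration $s'$ on $D$ let
\[
f(\gamma^s,s')=\frac1\lambda\log\sum_{\sigma_B}\exp\lambda\Big(H_B(\sigma_B)+\sum_{e\in\Pi}G^s_e(s',\sigma_B)\Big).
\]
This is increasing and $\sqrt{Mn}$-Lipschitz in $\gamma^s$. Its mean given $\omega$ is at most $F^+(B)+\eps Mn$. Let $\mathcal E_s$ be the event that $f(\gamma^s,s')>F^+(B)+(\eps+r)Mn$ for some $s'$ within distance $\delta M$ of $\pm s$ in each block of $D$. Gaussian concentration gives
\[
\Pp(\mathcal E_s\mid\omega)\le e^{(\ent(\delta)-r^2/2)Mn}=e^{-\ent(\delta)Mn}.
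\]
On $\mathcal C_A$, the configurations $\sigma$ and $\tau$ differ in a fraction between $\delta/2$ and $1-\delta/2$ on the blocks of each edge of $\Pi$. By Lemma~\ref{lem:fresh}, \eqref{eq:rhoprime} and (P2), the pair $(\J,\tau)$ therefore satisfies, except with probability $e^{-cMn}$,
\begin{equation}\label{eq:fresh}
\sum_{\sigma_D,\sigma_B}\1_{\mathcal C_A}\,e^{\lambda(H_\partial+H_B-F^+(B))}\le2^{Mn}e^{\lambda(r+9\eps)Mn}.
\end{equation}
Now $\mu(\sigma)=e^{-\iota(A)}e^{\lambda(H_\partial+H_B-F^+(B)-Y(B))}$. Sum this over the $\sigma$ in the event of the proposition. By \eqref{eq:kernel}, the sum of $e^{-\iota(A)}$ over $\sigma_{A\setminus D}$ is at most $1$. By \eqref{eq:fresh} the total is at most $2^{Mn}e^{-\lambda\eps Mn}$.
\end{proof}

\subsection{All contours at once}

Fix $x,y\in\T$. Let $\mathcal K_n$ be the family of sets $A$ such that $A$ and $B$ are connected, $|\partial A|=n$, and $A$ contains exactly one of $x,y$. Let $K$ be the smaller of $A$ and $B$. Let $K_i$ be the union of the dyadic cubes of side $2^i$ that are more than half filled by $K$, so that $K_0=K$. The next lemma is a torus version of the coarse-graining in \cite{FFS}.

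\begin{lemma}[Coarse-graining]\label{lem:coarse}
\textup{(a)} $|K\triangle K_i|\le C2^in$. \textup{(b)} $K_i=\emptyset$ if $4^i>Cn$ or $2^i=L$. \textup{(c)} As $A$ ranges over $\mathcal K_n$, $K_i$ takes at most $\exp(C(i+1)4^{-i}n)$ values.
\end{lemma}

\begin{proposition}\label{prop:uniform}
With probability at least $1-e^{-cM}$, $|Y(B)-\E Y(B)|\le C\eps Mn$ for all $n$ and all $A\in\mathcal K_n$.
\end{proposition}

\begin{proof}
\emph{(1) Decomposition.} Put $Y_0(B)=(H_\partial+H_B)(\sigma)-F(B)$. Then $Y_0(\emptyset)=0$ and $Y_0(\T)=-\iota(\T)/\lambda$. Treat the cases $K=B$ and $K=A$ separately. Define $X(U)=Y_0(U)$ in the first, and $X(U)=Y_0(\T)-Y_0(\T\setminus U)$ in the second. In both, $X(\emptyset)=0$ and
\[
Y(B)=F(B)-F^+(B)\pm\big(X(K)+\iota(K)/\lambda\big).
\]
The difference $X(U)-X(U')$ involves the addition or removal of at most $7|U\triangle U'|$ pieces. By (P1) and both parts of Lemma~\ref{lem:gauge}, it is $C\Lambda M|U\triangle U'|$-sub-Gaussian.

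The term $F^+(B)-F(B)$ is $\Lambda Mn$-sub-Gaussian, by Lemma~\ref{lem:gauge}(b) for the network in which bonds to the fixed spins of $D$ are fields. Since $|\mathcal K_n|\le e^{Cn}$, a union bound disposes of this term.

\emph{(2) Rounding to tiles.} Write $\iota=\sum_j\iota_j$, where $\iota_j$ retains, for each origin $o$, only the sites of level $j$. Then
\[
\Big|\iota(K)-\sum_j\iota_j(K_{i(j)})\Big|\le\sum_j\iota_j(K\triangle K_{i(j)})=:\Xi .
\]
A given site has level $j$ for a fraction at most $3\cdot2^{-j}$ of the origins. Since $\sum_j2^{i(j)-j}<\infty$, \eqref{eq:kernel} and Lemma~\ref{lem:coarse}(a) give $\E e^\Xi\le e^{CMn}$. As $\lambda\ge M$, a union bound shows that $\Xi/\lambda$ and its mean are at most $\eps Mn$ for all $A$, except with probability $e^{-cM}$.

\emph{(3) Unions of tiles.} Fix $o$. Given the blocks of level above $j$, the $j$-cells are independent under $\mu$. The terms of $\iota^o$ at the level-$j$ sites of one tile and one cell $Q$ therefore telescope. Their sum is the logarithm of a ratio of two pinned partition functions that involve only the pieces touching $Q$.

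Each cell meets at most $C2^{3j/20}$ tiles. If $U$ is a union of $j$-tiles, the cells that meet $U$ have total volume at most $C2^{3j/20}|U|$. So the squared Lipschitz constant of $\iota_j(U)/\lambda$, as a function of $\hat g$, is at most $C\Lambda M2^{9j/20}|U|$.

\emph{(4) Chaining.} We have $X(K)+\lambda^{-1}\sum_j\iota_j(K_{i(j)})=\sum_i\Delta_i$, where
\[
\Delta_i=X(K_i)-X(K_{i+1})+\frac1\lambda\sum_{j:\,i(j)\le i}\big(\iota_j(K_i)-\iota_j(K_{i+1})\big).
\]
In this sum $9j/20\le i/2$. By (1), (3) and Lemma~\ref{lem:coarse}(a), $\Delta_i$ is $C\Lambda M2^{3i/2}n$-sub-Gaussian. It depends on $A$ only through $(K_i,K_{i+1})$. The probability that $|\Delta_i-\E\Delta_i|>2^{-i/8}\eps Mn$ for some $n$, $i$ and $A\in\mathcal K_n$ is therefore at most
\[
\sum_{n\ge1}\ \sum_{i:\,4^i\le Cn}2\exp\big(C(i+1)4^{-i}n-cM2^{-7i/4}n\big).
\]
For large $M$ the negative term dominates. Moreover $2^{-7i/4}n\ge n^{1/8}/C$ in this range, so the sum is at most $e^{-cM}$.
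\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Suppose that $\chi_x=1$ and $\chi_y=0$. Remove from $\T$ the component of $x$ in $\{\chi=1\}$, and let $B$ be the component of $y$ in what remains. Then $A=\T\setminus B$ lies in some $\mathcal K_n$, and $\mathcal C_A$ occurs. By \eqref{eq:mean} and Proposition~\ref{prop:uniform}, except with probability $e^{-cM}$ we have $Y(B)\ge c_2Mn/2>(r+10\eps)Mn$. By Proposition~\ref{prop:cut} the remaining probability is at most $\sum_{n\ge1}e^{Cn-cMn}$. The case $\chi_x=0$, $\chi_y=1$ is the same.
\end{proof}

\section{Random energies from pair couplings}\label{sec:gadget}

This section proves Theorem~\ref{thm:B}. Its notation is independent of Section~\ref{sec:transfer}.

\subsection{Ruelle cascades}

An overlap array $(R_{ll'})$ satisfies the Ghirlanda--Guerra identities if
\begin{equation}\label{eq:GG}
r\,\E f\psi(R_{1,r+1})=\E f\,\E\psi(R_{12})+\sum_{l=2}^r\E f\psi(R_{1l})
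\end{equation}
for all $r\ge2$, all continuous $\psi$, and all continuous functions $f$ of the overlaps of the first $r$ replicas. We use four known facts.

\smallskip\noindent(F1) A limiting overlap array that satisfies \eqref{eq:GG} has $R_{12}\ge0$. The law of its off-diagonal part is determined by the law $\zeta$ of $R_{12}$ and is continuous in $\zeta$. For finitely supported $\zeta$ it is the law generated by a Ruelle cascade \cite[Ch.~2]{Pan}. We call it the \emph{cascade array} of $\zeta$.

\smallskip\noindent(F2) Take finitely many Gaussian processes, independent of a random Gibbs measure, whose covariances are fixed polynomials in the overlap. If the overlap array converges in law, then so do, jointly, the Gibbs averages of continuous functions of the overlaps and these processes that grow at most exponentially \cite[Thms.~1.3, 1.4 and their proofs]{Pan}.

\smallskip
Let $q_*>0$ be the maximum of the support of $\zeta$, and put $m(t)=\zeta([0,tq_*])$ for $t<1$. For $v>0$ let $u$ and $X$ solve
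\[
\partial_tu=-v\big(\tfrac12u_{xx}+m(t)uu_x\big),\quad u(1,x)=\tanh x,\qquad
dX_t=v\,m(t)u(t,X_t)\,dt+\sqrt v\,dB_t,
\]
with $X_0=0$. Put $\Gamma_v(t)=\E u(t,X_t)^2$. The $x$-derivatives of $u$ are bounded uniformly in $\zeta$, and $\Gamma_v$ is continuous in $m(\cdot)$ \cite{AC}. By It\^o's formula, $\Gamma_v(0)=0$ and
\begin{equation}\label{eq:Gamma}
\Gamma_v'=v\,\E u_x^2,\qquad\Gamma_v''=v^2\,\E\big(u_{xx}^2-2m(t)u_x^3\big)\quad\text{a.e.}
\end{equation}

\smallskip\noindent(F3) Tilt a cascade by $\prod_{i\le n}\cosh z_i(\sigma)$, where the $z_i$ are independent centred Gaussian processes with covariance $R/q_*$. The law of the overlap array does not change. Given $R_{12}=q$, the tilted mean of $\prod_{i\in S}\tanh z_i(\sigma^1)\tanh z_i(\sigma^2)$ is $\Gamma_1(q/q_*)^{|S|}$. For finite cascades this is the invariance in \cite[Lemma~3 and \S3]{PT}. The general case follows by (F1) and (F2).

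\smallskip\noindent(F4) Consider the SK model with variance $\beta_1^2/N$ for each pair. If $\beta_1>1$ is close to $1$, the support of its Parisi measure is an interval $[0,q_*]$ with $q_*>0$ \cite{Zhou}; see \cite{Lop} for all $\beta_1>1$. The optimality condition on the support \cite{AC} reads $\Gamma_v(t)=tq_*$ for $0\le t\le1$, with $v=\beta_1^2q_*$.

\smallskip
For the Parisi measure let $m=\zeta([0,q_*))$, which is positive, and let $T=\tanh X_1$. Then $\E T^2=q_*$. Letting $t\uparrow1$ in \eqref{eq:Gamma} gives
\begin{equation}\label{eq:smallm}
1=\beta_1^2\,\E(1-T^2)^2\le\beta_1^2(1-q_*),\qquad
m=\frac{2\,\E T^2(1-T^2)^2}{\E(1-T^2)^3}\le\frac{2q_*}{(1-q_*)^3}.
\end{equation}
Thus $m\to0$ as $\beta_1\downarrow1$.

\subsection{A cascade from pair couplings}

Call $\zeta$ \emph{realizable} if there is a sequence of networks, each with a distinguished set of \emph{output} spins, whose output overlap arrays converge in law to the cascade array of $\zeta$. By (F1), the realizable laws form a weakly closed set.

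The usual way to obtain \eqref{eq:GG} is to add small $p$-spin terms, which are not available in a network. We use a few extra spins instead.

\begin{lemma}\label{lem:SK}
The Parisi measure of the SK model is realizable.
\end{lemma}

\begin{proof}
A \emph{probe of order $p$} is a new spin with a field, bonds from it to $p$ of the SK spins, and a field on each of these $p$ spins. All $2p+1$ weights equal $1$. Let $n=\lfloor\log N\rfloor$. Attach $n$ probes of each order $p\le n$ to disjoint sets of SK spins. The output spins are the $N$ SK spins.

\emph{(1) The identities.} Fix $p$, and let $f$ be as in \eqref{eq:GG}. Let $y=(y_0,y_1,\dots,y_p,y'_1,\dots,y'_p)$ be the couplings of one probe of order $p$, gauge-fixed by the first replica. Let $\varphi$ be Lipschitz with compact support. By Lemma~\ref{lem:gauge}(a), the average of $\varphi(y)$ over the $n$ probes of order $p$ has variance $O(1/n)$. By symmetry among these probes,
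\begin{equation}\label{eq:indep}
\E\varphi(y)f-\E\varphi(y)\,\E f\to0 .
\end{equation}

Let $\langle\cdot\rangle_0$ be the Gibbs average without this probe, whose SK spins are $i_1,\dots,i_p$. With $q_j=\sigma_{i_j}\sigma^1_{i_j}$, put
\[
V_y(\sigma)=\cosh\Big(y_0+\sum_jy_jq_j\Big)e^{\sum_jy_j'q_j},\qquad
\Psi_f(y)=\E\Big\langle\frac{f\,\prod_{l=2}^rV_y(\sigma^l)}{\langle V_y\rangle_0^r}\Big\rangle_0 ,
\]
where $\sigma^1$ is held fixed in the inner average. The change of variables in Lemma~\ref{lem:gauge} shows that $\E\varphi(y)f$ is the standard Gaussian integral of $\varphi(y)e^{y\cdot\1}\Psi_f(y)$. The functions $\Psi_f$ are locally bounded and equicontinuous, uniformly in $N$. Hence \eqref{eq:indep} implies $\Psi_f(y)-\Psi_1(y)\,\E f\to0$ for every $y$.

Choose $y_j=-\frac12$ and $y_j'=\frac12$ for $j\ge1$, and $e^{-2y_0}=t$. Then $V_y(\sigma^l)$ is a constant multiple of $1+tw_l$, where $w_l=\exp\sum_j\sigma^l_{i_j}\sigma^1_{i_j}$. Expanding in $t$,
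\[
\E\langle f\rangle_0-\E f+t\Big(\E\Big\langle f\Big(\sum_{l=2}^rw_l-rw_{r+1}\Big)\Big\rangle_0+\E f\;\E\langle w_2\rangle_0\Big)=O(t^2)+o(1).
\]
Let $N\to\infty$ and then $t\to0$. Both coefficients must tend to zero. The first shows that removing the probe does not change the limiting array. In the second, $i_1,\dots,i_p$ are exchangeable with the $N-o(N)$ spins that carry no probe. So $w_l$ can be replaced by $(\cosh1+R_{1l}\sinh1)^p$. Together with the constants, these functions span all polynomials as $p$ varies. Every limiting array thus satisfies \eqref{eq:GG}. This argument works for any variance of the SK couplings.

\emph{(2) The overlap law.} We follow Aizenman, Sims and Starr \cite{ASS}. The probes change $\E\log Z_N$ by $O(\log^3N)$. Hence $N^{-1}\E\log Z_N$ tends to the minimum of the Parisi functional $\mathcal P$ \cite{Tal}. The number $n$ changes at only $O(\log N)$ sizes up to $N$. So there is a subsequence that avoids these changes and along which $\limsup\E\log(Z_{N+1}/Z_N)\le\min\mathcal P$. Along it,
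\[
\E\log(Z_{N+1}/Z_N)=\E\log\langle2\cosh z(\sigma)\rangle'-\E\log\langle e^{z'(\sigma)}\rangle' .
\]
Here $\langle\cdot\rangle'$ is the $N$-spin system with probes and variance $\beta_1^2/(N+1)$. The Gaussian processes $z,z'$ have covariances $\beta_1^2R+o(1)$ and $\beta_1^2R^2/2+o(1)$. By (1), along a further subsequence the array of $\langle\cdot\rangle'$ tends to the cascade array of some $\zeta$. The right side then tends to $\mathcal P(\zeta)$ \cite[Ch.~3]{Pan}. Thus $\zeta$ minimizes $\mathcal P$.
\end{proof}

\subsection{Making the states orthogonal}

\begin{proposition}\label{prop:orth}
There are $m\in(0,1)$ and $q>0$ such that $m\delta_0+(1-m)\delta_q$ is realizable.
\end{proposition}

\begin{proof}
\emph{(1) One layer.} Let $\zeta$ be realizable. To a realizing network with $N$ output spins add $n$ new spins. Join each of them to every output spin by a bond of variance $1/(Nq_*)$. Summing over the new spins produces the tilt of (F3). Let $R'$ be the overlap of the new spins. By (F2) and (F3), with $|S|=0,1,2$,
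\[
\limsup\E\big(R'_{12}-\Gamma_1(R_{12}/q_*)\big)^2\le1/n
\]
along the realizing sequence, for any continuous extension of $\Gamma_1$. Let $n\to\infty$ slowly and declare the new spins to be the output. The identities \eqref{eq:GG} are preserved when a continuous function is applied to all overlaps. Hence the image of $\zeta$ under $q\mapsto\Gamma_1(q/q_*)$ is realizable.

\emph{(2) Contraction.} If $m(\cdot)\equiv0$, then $\Gamma_1$ equals $\Gamma^0(t)=\sum_{j\text{ odd}}a_jt^j$, where the $a_j$ are the squared Hermite coefficients of $\tanh$. With $\eta_0=\sum_{j\ge3}a_j>0$ we have $\Gamma^0(t)\le t\Gamma^0(1)-\eta_0t(1-t)$.

Now suppose that $\zeta([0,q_*))=m$. By Duhamel's formula, $u,u_x,u_{xx}$ are uniformly within $Cm$ of their values for $m(\cdot)\equiv0$. Also $|X_t-B_t|\le m$. By \eqref{eq:Gamma}, $\Delta=\Gamma_1-\Gamma^0$ satisfies $|\Delta(1)|+\|\Delta''\|_\infty\le Cm$. Since $\Delta(0)=0$, it follows that $|\Delta(t)-t\Delta(1)|\le Cm\,t(1-t)$. For small $m$ we obtain
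\begin{equation}\label{eq:contract}
\tfrac12\Gamma^0(1)\le\Gamma_1(1)\le1,\qquad 0\le\frac{\Gamma_1(t)}{\Gamma_1(1)}\le t-\frac{\eta_0}2\,t(1-t).
\end{equation}

\emph{(3) Iteration.} By \eqref{eq:smallm} and Lemma~\ref{lem:SK}, we can start from a realizable $\zeta$ with $m>0$ this small. By \eqref{eq:contract}, each layer keeps the mass $1-m$ at the top of the support, and the top stays above $\Gamma^0(1)/2$. Every other point tends to $0$ under iteration. Take a subsequential weak limit.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

\emph{(1) Terminals.} Take networks that realize the law of Proposition~\ref{prop:orth}. Join each of $k$ terminals to each of the $N$ output spins by a bond of variance $r^2/(Nq)$, where $r>0$. Replace every field by a bond to one additional free spin. This turns the partition function $Z_+(s)$ into $Z_+(s)+Z_+(-s)$, and the network now has only pair bonds.

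The limiting cascade has orthogonal states. Their weights are proportional to the points $\pi_\alpha$ of a Poisson process of intensity $mx^{-1-m}dx$. By (F2), the table converges in law to the centred version of $\log S(s)$, where
\[
S(s)=\frac{\sum_\alpha\pi_\alpha V_s(z_\alpha)}{(\E V_s^m)^{1/m}},\qquad V_s(z)=2\cosh(r\,s\cdot z),
\]
and the $z_\alpha$ are i.i.d.\ standard Gaussian in $\mathbb R^k$. Covariances also converge. Indeed, by Jensen's inequality the Gibbs average of the exponential of the terminal field, and its reciprocal, have bounded expectations.

\emph{(2) Strong coupling.} Let $s$ run over representatives of the classes modulo sign. For $t_s\ge0$,
\[
\E\exp\Big(-\sum_st_sS(s)\Big)=\exp\Big(-C_m\,\frac{\E(\sum_st_sV_s)^m}{\E V_s^m}\Big),
\]
where $C_m$ depends only on $m$. If $s\ne\pm s'$, then $|s\pm s'|^2\le4(k-1)$. Hence
\[
\E\min(V_s,V_{s'})^m\le\E(V_sV_{s'})^{m/2}\le4e^{m^2r^2(k-1)/2},\qquad\text{while}\quad\E V_s^m\ge e^{m^2r^2k/2}.
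\]
For $x_s\ge0$ we have $0\le\sum x_s^m-(\sum x_s)^m\le\sum_{s\ne s'}\min(x_s,x_{s'})^m$. So as $r\to\infty$ the Laplace transform tends to $\exp(-C_m\sum_st_s^m)$, and the $S(s)$ become independent. Their common law is positive $m$-stable and does not depend on $r$. Its logarithm has a finite variance $b^2>0$. Therefore the covariance of the table tends to $b^2(\1\{s=\pm s'\}-2^{1-k})$.

\emph{(3) Equal variances.} A path of $\ell$ standard Gaussian bonds has effective coupling $X=\operatorname{artanh}\prod_{i\le\ell}\tanh\beta J_i$. It is symmetric, and
\[
\prod_{i\le\ell}|\tanh\beta J_i|\le|X|\le\beta|J_1|\prod_{2\le i\le\ell}|\tanh\beta J_i| .
\]
So $v_\ell=\E X^2$ and $\E X^4/v_\ell$ both tend to zero as $\ell\to\infty$. Replace each bond of variance $v$ by $\lceil v/v_\ell\rceil$ parallel paths of length $\ell$. By Lyapunov's theorem their total effective coupling tends to $N(0,v)$, with convergence of second moments. The table is a Lipschitz function of the effective couplings, so its covariance converges. Any sufficiently large $\ell$ proves the theorem. \qed

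\section{The lattice and the proof of Theorem~\ref{thm:A}}\label{sec:lattice}

\subsection{Construction}

Fix $a,\delta,\eps,k$ as in Section~\ref{sec:transfer}, and put $\eps_0=\eps/16$. Take a graph from Theorem~\ref{thm:B} at $\beta_0$, with a sufficiently small error and an even path length $\ell\ge6$. Glue many independent copies of it along their terminals, and call the result the \emph{gadget}. Apply the central limit theorem, and recall that $2^{1-k}\le\eps_0^2/4$. The table of the gadget can then be coupled with i.i.d.\ standard Gaussian entries so that, for some $b'>0$,
\begin{equation}\label{eq:gadget}
w(s)=b'\big(\gamma([s])+\epsilon(s)\big),\qquad\E\epsilon(s)=0,\quad\E\epsilon(s)^2\le\eps_0^2 .
\end{equation}
The errors $\epsilon(s)$ have all exponential moments.

Let $M$ be large, $N=(2M)^k$ and $\lambda=b'\sqrt{N/M}$. The edge piece has one copy of the gadget for each $j\in\{1,\dots,2M\}^k$, with its terminals identified with the block spins $j_1,\dots,j_k$. The site piece joins $\sigma_{x,1}$ to each other spin of its block by $\lceil a^2\lambda^2/v_\ell\rceil$ paths of length $\ell$. Placing these pieces on $\Z^3$ defines $\GG$, and $\cT$ is the set of block spins. Then \eqref{eq:EA} is a block model, in which the fields on terminals belong to the site pieces.

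\begin{lemma}\label{lem:verify}
There are $\Lambda,\theta>0$ such that, for every large $M$, \textup{(P1)} and \textup{(P2)} hold for $(\beta,h)$ in a neighbourhood of $(\beta_0,0)$. The neighbourhood can be chosen so that $\Pp(q_{x,i}\ne q_{x,1})=o(1)$ as $M\to\infty$, uniformly in $L,x,i$ and in $(\beta,h)$.
\end{lemma}

\begin{proof}
Each piece has $O(N)=O(\lambda^2M)$ bonds and vertices. This gives (P1), with some $\Lambda\ge1$, for $\beta\le2\beta_0$ and $h\le1$. Put $\theta=\eps/4\Lambda$, and first let $(\beta,h)=(\beta_0,0)$. By \eqref{eq:gadget},
\[
W_e(s)-G_e(s)=\bar W_e+\sqrt{M/N}\sum_j\epsilon_j(s_j).
\]
Here $\bar W_e$ does not depend on $s$, is centred, and is $\Lambda M$-sub-Gaussian. Hence $\E e^{2\theta|\bar W_e|}\le2e^{\theta\eps M/2}$.

Let $\rho^0$ be the maximum modulus of the last term. For small $t$ we have $\E e^{t\epsilon(s)}\le e^{t^2\eps_0^2}$. Since $M/N\to0$, it follows that $\E e^{\rho^0/\eps_0}\le2\cdot4^Me^M\le e^{4M}$, and so $\E e^{2\theta\rho^0}\le e^{\theta\eps M/2}$. By Cauchy--Schwarz, (P2) holds for edge pieces with strict inequality.

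For a site piece, $W_x=\bar W_x+\sum_i(X_i/\lambda)\sigma_{x,1}\sigma_{x,i}$, where $\bar W_x$ is bounded as above. The $X_i/\lambda$ are i.i.d., uniformly sub-Gaussian, and converge in law to $N(0,a^2)$. They can be coupled with the $z_{x,i}$ so that $\E\exp|X_i/\lambda-az_{x,i}|\to1$. This gives (P2) strictly. Moreover $\langle\sigma_{x,1}\sigma_{x,i}\rangle=\tanh(X_i+X')$ with $X'$ independent of $X_i$. As $\lambda\to\infty$, the mean square of this expression tends to $1$, uniformly in the law of $X'$.

For fixed $M$ the pieces are finite, so the strict inequalities persist near $(\beta_0,0)$. The last estimate also persists. Indeed, resetting the parameters to $(\beta_0,0)$ on the paths from $\sigma_{x,1}$ to $\sigma_{x,i}$ changes the Gibbs measure by a factor that tends to $1$ in probability, uniformly in $L$.
\end{proof}

\subsection{Distant states}

For configurations $\sigma,\sigma'$ and a fixed edge $e=xy$ of $\T$, let $\dist(\sigma,\sigma')$ be the fraction of the $2M$ spins of $e$ at which they differ, minimized over a global sign.

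\begin{lemma}\label{lem:distant}
$\Pp(\dist(\sigma,\tau)>\delta)\ge cN^{-2}$, where $c$ does not depend on $M$ or $L$.
\end{lemma}

\begin{proof}
Resample the $N$ gadgets of $e$ one at a time, together with their ideal entries. Let $G^t_e$ be the ideal energy after $t$ steps. Let $\sigma^0,\dots,\sigma^N$ be conditionally independent Gibbs samples of the successive systems, each of which has the original law. By Lemma~\ref{lem:gauge}(a), $W_e(\sigma)$ is $\Lambda M$-sub-Gaussian. With Lemma~\ref{lem:energy} and (P2) this gives
\begin{equation}\label{eq:high}
\Pp\big(G_e^t(\sigma^t)<c_1M/2\big)\le e^{-cM}.
\end{equation}

Take $\Pi=\{e\}$. Let $G_e^{t,s}$ use the new entries for the first $t$ gadgets and $\gamma^s$ for the others. Let $\mathcal E_s$ be the event that $G_e^{t,s}(s')\ge c_1M/4$ for some $s'$ with $\dist(s,s')\le2\delta$. Since $\delta$ is small,
\[
\Pp(\mathcal E_s\mid\omega)\le2e^{2M\ent(2\delta)-c_1^2M/32}\le e^{-c_1^2M/64}.
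\]
Apply Lemma~\ref{lem:fresh} with $\tau=\sigma^0$. The bound \eqref{eq:rhoprime} also holds for $G^t_e-G_e^{t,s}$, and this difference vanishes identically when $t=N$. Together with \eqref{eq:high} this shows that
\[
\Pp\big(\delta<\dist(\sigma^0,\sigma^t)\le2\delta\big)\le e^{-cM},\qquad\Pp\big(\dist(\sigma^0,\sigma^N)\le2\delta\big)\le e^{-cM}.
\]
As $N$ is polynomial in $M$, with probability at least $\frac12$ the distance from $\sigma^0$ jumps over $(\delta,2\delta]$. So $\Pp(\dist(\sigma^{t-1},\sigma^t)>\delta)\ge1/(2N)$ for some $t$.

Resampling one gadget changes the exponent in \eqref{eq:EA} by at most a random variable $\Delta$ with $\E e^{4\Delta}$ bounded independently of $M$. The Gibbs measure changes by a factor at most $e^{2\Delta}$. By Cauchy--Schwarz, $(2N)^{-2}\le\E e^{4\Delta}\;\Pp(\dist(\sigma,\tau)>\delta)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

Theorem~\ref{thm:transfer} applies by Lemma~\ref{lem:verify}. We fix $M$ large and then $\eta$ small.

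(i) By Lemma~\ref{lem:verify} and Markov's inequality, with probability $1-o(1)$ we have $\chi^\pm_x=1$ for the sign $q_{x,1}$, and likewise at $y$. The events $\chi_y^+=1$ and $\chi_y^-=1$ are disjoint. So Theorem~\ref{thm:transfer} gives $q_{x,1}=q_{y,1}$ with probability $1-o(1)$. Hence $\E\langle\sigma_u\sigma_v\rangle^2=\E q_uq_v=1-o(1)$, uniformly in $L$ and $u,v\in\cT$. All terms $\E q_uq_v$ of $\E R^2$ are nonnegative and $\cT$ has positive density, so $\E R^2\ge c$.

(ii) The first bound follows from $\E R_\cT^2=1-o(1)$. If $\dist(\sigma,\tau)>\delta$, then $\chi^\pm_x=\chi_y^\pm=1$ fails for both signs. By Lemma~\ref{lem:distant} and Theorem~\ref{thm:transfer},
\[
\Pp(\chi_x^+=\chi_x^-=0)\ge cN^{-2}-2e^{-cM}.
\]
By Markov's inequality, except with probability $4e^{-cM}$ at least half of all blocks have the same values of $\chi^+$ and $\chi^-$ as $x$. A block with $\chi^+=\chi^-=0$ has overlap of modulus at most $1-2\delta$. Thus $\Pp(|R_\cT|\le1-\delta)\ge cN^{-2}-6e^{-cM}$, which is positive and independent of $L$.

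(iii) Let $m_u^r(\cdot)$ be the mean of $\sigma_u$ in the ball of radius $r$ about $u$, as a function of the boundary condition. Suppose that the Gibbs state is almost surely unique. Then the oscillation of $m_u^r$ tends to zero almost surely as $r\to\infty$. By the Markov property, for distant $u,v$ the averages $\langle\sigma_u\rangle$, $\langle\sigma_v\rangle$ and $\langle\sigma_u\sigma_v\rangle$ are close in mean to $m^r_u(+)$, $m^r_v(+)$ and their product. These two variables are independent. Hence $\operatorname{Var}R_\cT\to0$ as $L\to\infty$, contrary to (ii). Uniqueness is a translation-invariant event, so its probability is zero.

For $v$ outside the ball, $|\langle\sigma_u\sigma_v\rangle|\le\max|m_u^r|$. By compactness, $\max|m_u^r|$ decreases to $\sup_\nu|\nu(\sigma_u)|$. So (i) gives $\E\sup_\nu\nu(\sigma_u)^2\ge1-\vartheta$. At $h=0$, a Gibbs state that is not flip-invariant therefore exists with positive probability, and hence almost surely. \qed

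\begin{remark}[Embedding in $\Z^d$]\label{rem:Zd}
The graph $\GG$ arises from a periodic multigraph by subdividing each edge into $\ell$ bonds. Each edge of the multigraph joins vertices of different orbits, in the same or in adjacent unit cells. Place the $i$-th vertex of the unit cell $x$ at $(2x,e_i)\in\Z^3\times\{0,1\}^{d-3}$. The ends of an edge are then joined by a geodesic of length $\ell'\in\{2,4\}$ that is disjoint from its translates. (If $\ell'=4$, change $e_i$ to $e_j$ between the two steps in $\Z^3$.) Reserve $(\ell-\ell')/2$ further coordinates for each orbit of edges. Route the edge by raising these coordinates, following the geodesic, and lowering them. The routes have disjoint interiors, so $\GG$ is a subgraph of $\Z^d$.
\end{remark}

\section{Discussion and open problems}\label{sec:discussion}

\emph{The cubic lattice.} Theorem~\ref{thm:A} shows that short range, bounded degree, periodicity and dimension three do not rule out spin-glass order, a broad overlap distribution, or a transition in a field. It does not say whether any of these occurs on $\Z^3$ itself. Our construction creates a gap in the overlap, and no such gap is expected there.

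\emph{All low temperatures.} The transfer theorem allows arbitrarily large $\lambda$. The restriction to a temperature window comes from Theorem~\ref{thm:B}, which uses a near-critical SK model. A version of that theorem uniform as $\beta\to\infty$ should give order at all low temperatures on a single lattice.

\emph{Other coupling laws.} Lemma~\ref{lem:gauge} uses the strong log-concavity of the Gaussian density. We have no substitute for $\pm J$ couplings.

\emph{Two dimensions.} In the plane the count in Lemma~\ref{lem:coarse}(c) has $2^{-i}$ in place of $4^{-i}$. The chaining in Proposition~\ref{prop:uniform} then fails, as it does for the random-field Ising model.

\appendix
\section{Proofs of auxiliary lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Let $O_x$ be the set of $z$ for which the maximizer, which is almost surely unique, lies within distance $td$ of $x$. If $x$ is within $t^2d$ of the maximum for $z$, then $z+tx\in O_x$, because the shift favours $x$ by $2t$ for each differing coordinate. The Cameron--Martin formula and H\"older's inequality give $\Pp(z+tx\in O_x)\le e^{td/2}\Pp(z\in O_x)^{1-t}$. Also $\sum_x\Pp(z\in O_x)\le e^{d\ent(t)}$. By H\"older's inequality again, $\sum_x\Pp(z\in O_x)^{1-t}\le2^{td}e^{d\ent(t)}$.
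\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:convert}]
Let $p_l=\Pp(X_l=1\mid\J,X_{<l})$. Using fresh randomness, let $V_l$ be uniform on $(1-p_l,1)$ if $X_l=1$, and uniform on $(0,1-p_l)$ otherwise. Given $\J$, $X_{<l}$ and $V_{<l}$, the variable $V_l$ is uniform on $(0,1)$. Let $z'_l$ be its standard Gaussian quantile. Then $z'$ is standard Gaussian and independent of $\J$. Moreover $\E z_l'X_l=\E\psi(p_l)$, where $\psi(p)$ is twice the Gaussian density at the $p$-quantile. The function $\psi$ is continuous and positive on $(0,1)$, so $\ent\le c/2+C\psi$ for some $C=C(c)$. Since $\sum_l\E\ent(p_l)=\Ent(X\mid\J)\ge cd'$, we get $\sum_l\E\psi(p_l)\ge cd'/2C$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coarse}]
Let $Q$ be a box with sides between $2^i$ and $2^{i+1}$. By the discrete Poincar\'e inequality, $\min(|Q\cap K|,|Q\setminus K|)$ is at most $C2^i$ times the number of edges of $\partial A$ in $Q$. Summing over dyadic cubes gives (a).

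Apply the same inequality to the union of two adjacent cubes of which exactly one lies in $K_i$. This union contains at least $4^i/C$ edges of $\partial A$. So the boundary of $K_i$ consists of at most $N_i=C4^{-i}n$ faces of cubes. Since $|K|\le|\T|/2$, we have $K_i\ne\T$, and (b) follows. Parts (a) and (b) give $|K|\le Cn^{3/2}$. Hence whichever of $x,y$ lies in $K$ is within distance $C\sqrt n$ of $\partial A$.

Next we show that $\partial A$ lies in a small connected set, following Tim\'ar \cite{Tim}. The cycle space of $\T$ modulo $2$ is generated by the plaquettes and three coordinate circles. If $n<L^2$, choose the circles to avoid $\partial A$. Otherwise their total length is at most $3n$. Call two edges of $\partial A$ linked if they lie on a common generator. A class of the equivalence relation so generated meets each generator in an even number of edges, and is therefore a cut. Because $A$ and $B$ are connected, $\partial A$ contains no smaller nonempty cut, so there is only one class. Consequently some walk of length at most $Cn$, starting at $x$ or $y$, visits every edge of $\partial A$.

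For each boundary face of $K_i$ mark a site of this walk within distance $C2^i$ of the face. List the marked sites in the order of the walk. The list has at most $N_i$ increments, of total length at most $Cn$. Give each list the weight $\exp(-4^{-i}\cdot\text{total length})$. Our lists have weight at least $e^{-CN_i}$, while all lists with $l$ increments have total weight at most $2(C4^{3i})^l$. When $N_i\ge1$ there are thus at most $e^{C(i+1)N_i}$ possible lists. Each marked site leaves boundedly many choices for its face, and the faces determine $K_i$ up to complement. When $N_i<1$, $K_i$ is empty. This proves (c).
\end{proof}

\end{document}
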